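\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Vv}{\mathcal{V}}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mythm}{Theorem}
\renewcommand{\themythm}{\Alph{mythm}}
\newtheorem{mycor}[mythm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial sharpness of homotopy criteria]{Polynomial sharpness of the homotopy criteria from graphical mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

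\begin{abstract}
Graphical mean curvature flow contracts every map $\Sp^m\to\Sp^n$ whose $2$-dilation lies below a bound of order $m/n$. We prove that this criterion is sharp up to a fixed power, uniformly in both dimensions. For every $m\ge2$ we obtain a homotopically non-trivial map $\Sp^m\to\Sp^2$ with Lipschitz constant at most $m^C$, so the thresholds introduced by Assimos, Savas-Halilaj and Smoczyk grow polynomially. The same growth occurs for every closed target with finite fundamental group. In addition, every stable homotopy class of spheres has a representative with Lipschitz constant less than $500$. These results come from one estimate: after suspension, the Lipschitz constant of a long composition is controlled by its worst factor.
\end{abstract}
\maketitle

\section{Introduction and summary}

\noindent Let $f:M\to N$ be a smooth map between Riemannian manifolds, with singular values $\lambda_1\ge\lambda_2\ge\cdots$. Its \emph{$2$-dilation} is
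$$\Dil_2(f):={\sup}_M\,\lambda_1\lambda_2\le\Lip(f)^2,$$
and $f$ is \emph{strictly area decreasing} if $\lambda_1\lambda_2<1$ everywhere. The main topological application of the graphical mean curvature flow is that it deforms maps of small $2$-dilation into constant maps. We ask how far the bounds required by the flow are from those imposed by topology.

Gromov \cite{gromov96} showed that a map $\Sp^m\to\Sp^n$ between unit spheres is null-homotopic when its $2$-dilation is sufficiently small. Using the flow, Tsui and Wang \cite{tw} proved that $\Dil_2(f)<1$ is enough. For maps into $\Sp^2$, Assimos, Savas-Halilaj and Smoczyk \cite{ass} raised this bound to $m-1$. They posed the problem of finding the optimal constant $\mathfrak c_m$, for which they obtained
$$m-1\le\mathfrak c_m<\infty.$$
Tsai, Tsui and Wang \cite{ttw} then proved that, for $m\ge n\ge2$, the flow contracts all maps with
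\begin{equation}\label{ttwbound}
\Dil_2(f)<\frac{2m-n-1}{n-1}.
\end{equation}
Related rigidity results are due to Lee, Tam and Wan \cite{ltw}.

Much less is known in the opposite direction, where one has to construct \emph{essential}, that is homotopically non-trivial, maps of small dilation. Gromov's estimates \cite{gromov78} concern rational invariants in fixed dimensions, and DeTurck, Gluck and Storm \cite{dgs} treat the Hopf fibrations. For $m\ge2n$ the group $\pi_m(\Sp^n)$ is finite, and hardly any torsion class has a known Lipschitz bound; see the discussions by Guth \cite[Section 1]{guth} and Cheng \cite[Section 1.6]{cheng}. The standard infinite families of essential maps are compositions whose length is proportional to $m$. Multiplying the Lipschitz constants of the factors gives a bound that is exponential in $m$, and we are not aware of any better bound in the literature.

The following two numbers make the question precise.

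\begin{definition}\label{def}
Let $N$ be a closed Riemannian manifold, let $m\ge2$, and equip
$$\mathcal A_{m,c}(N):=\{f\in C^\infty(\Sp^m,N):\Dil_2(f)<c\}$$
with the $C^\infty$-topology.
\begin{enumerate}[\normalfont(a)]
\item We call $\mathcal A_{m,c}(N)$ contractible onto the constants if the inclusion $N\to\mathcal A_{m,c}(N)$ of the constant maps is a weak homotopy equivalence. The supremum of all $c>0$ with this property is denoted by $\mathfrak c_m(N)$.
\item The infimum of $\Dil_2(f)$ over all smooth essential maps $f:\Sp^m\to N$ is denoted by $\mathfrak e_m(N)$.
\end{enumerate}
\end{definition}

We have $\mathfrak c_m(N)\le\mathfrak e_m(N)$, and $\mathfrak c_m(\Sp^2)$ is the constant $\mathfrak c_m$ above. If contractibility in \cite{ass} is instead required of each single map, the resulting constant lies between $\mathfrak c_m(\Sp^2)$ and $\mathfrak e_m(\Sp^2)$. Our estimates cover both readings.

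The results are stated in Section \ref{results}. Theorem \ref{A} shows that $\mathfrak c_m$ grows polynomially, and Theorem \ref{B} shows that \eqref{ttwbound} is sharp up to a power for all pairs of spheres. Theorem \ref{C} treats general targets and Theorem \ref{D} the stable range. The upper bounds in the first three theorems follow from Theorem \ref{E}, a polynomial estimate for the iterates of any map $\Sigma^dZ\to Z$ with $d\ge1$. All lower bounds come from \cite{ttw}. We do not determine the optimal exponent, and hence not the exact value of $\mathfrak c_m$.

The key step is Lemma \ref{main lemma}. It regards the intermediate values of a composition as independent variables and records by how much each step fails to hold. This device is familiar from multiple shooting and from Cook's encoding of computations \cite{cook}. Here it changes the homotopy class only by a suspension. Three further ideas have precedents. Guth \cite{guth} used suspension coordinates to reduce dilation in fixed dimensions. Gromov obtained polynomial bounds for embedded tori by repeatedly halving the dimension \cite{gromov18}, and he used Veronese maps to obtain immersions of bounded curvature \cite{gromov22}. The proofs of the main results are completed in Section \ref{proofs}.

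\section{Upper bounds for the dilation thresholds}\label{results}

\noindent All spheres have radius one, and all manifolds are connected. We begin with the problem raised in \cite{ass}.

\begin{mythm}\label{A}
There is an absolute constant $C$ such that, for every $m\ge2$, there exists a smooth essential map $f:\Sp^m\to\Sp^2$ with $\Lip(f)\le m^C$. Moreover,
$$2m-3\le\mathfrak c_m(\Sp^2)\le\mathfrak e_m(\Sp^2)\le m^{2C}.$$
\end{mythm}

When both dimensions vary, the threshold is governed by their ratio.

\begin{mythm}\label{B}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}[\normalfont(a)]
\item For all $m\ge n\ge2$,
$$\frac mn\le\mathfrak c_m(\Sp^n)\le C\Big(\frac mn\Big)^C.$$
\item If $m>n\ge3$ and $m-n\equiv3\pmod4$, then there exists a smooth, stably essential map $f:\Sp^m\to\Sp^n$ with $\Lip(f)\le C(m/n)^C$.
\end{enumerate}
\end{mythm}

Polynomial growth is not particular to spherical targets.

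\begin{mythm}\label{C}
Let $N$ be a closed Riemannian manifold of dimension $n\ge2$ with finite fundamental group and sectional curvature $\sigma_N$. There is a constant $C$, depending on $N$, such that the following hold.
\begin{enumerate}[\normalfont(a)]
\item For all $m\ge n$,
$$\frac{2m-n-1}{(n-1)\max\sigma_N}\le\mathfrak c_m(N)\le m^C.$$
\item For every $m$ in some infinite arithmetic progression, there exists a smooth essential map $f:\Sp^m\to N$ with $\Lip(f)\le m^C$.
\end{enumerate}
\end{mythm}

In the stable range we can control every homotopy class, with an explicit constant.

\begin{mythm}\label{D}
Let $a,b\ge1$ and let $g:\Sp^a\to\Sp^b$ be continuous. For all sufficiently large $n$, the suspension $\Sigma^ng$ is homotopic to a smooth map with Lipschitz constant less than $500$. In particular, for each $s\ge1$ there exists $n_s$ such that every class in $\pi_{n+s}(\Sp^n)$, $n\ge n_s$, contains such a map.
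\end{mythm}

Given a pointed map $v:\Sigma^dZ\to Z$, its $k$-th iterate is
$$v^k:=v\circ\Sigma^dv\circ\cdots\circ\Sigma^{(k-1)d}v:\Sigma^{kd}Z\to Z .$$

\begin{mythm}\label{E}
Let $Z$ be a finite pointed CW complex, let $a,b,d\ge1$, and let $\iota:\Sp^a\to Z$, $v:\Sigma^dZ\to Z$ and $g:Z\to\Sp^b$ be pointed maps. Set
$$\phi_k:=g\circ v^k\circ\Sigma^{kd}\iota:\Sp^{a+kd}\to\Sp^b.$$
There is a constant $C$ such that, for all $k,n\ge0$, the map $\Sigma^n\phi_k$ is homotopic to a smooth map $f:\Sp^{a+kd+n}\to\Sp^{b+n}$ with
$$\Lip(f)\le C\Big(1+\frac k{n+1}\Big)^C.$$
\end{mythm}

We record two consequences for the flow.

\begin{mycor}
Let $m_i\ge n_i\ge2$. The thresholds $\mathfrak c_{m_i}(\Sp^{n_i})$ are bounded if and only if the ratios $m_i/n_i$ are bounded. For every $R\ge1$, the criterion \eqref{ttwbound} is optimal in the range $m\le Rn$ up to a factor depending only on $R$.
\end{mycor}
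\begin{proof}
Both claims follow from Theorem \ref{B}(a), since the right hand side of \eqref{ttwbound} is at least $1$.
\end{proof}

\begin{mycor}
There is an absolute constant $C$ with the following property. If $m\ge2$ and $N$ is a round $2$-sphere with $\sigma_N\ge m^C$, then there exists a strictly area decreasing map $\Sp^m\to N$ whose graphical mean curvature flow does not subconverge uniformly to a constant map.
\end{mycor}
\begin{proof}
Replacing the unit sphere by $N$ divides the $2$-dilation by $\sigma_N$. For a suitable $C$, the essential map of Theorem \ref{A} therefore becomes strictly area decreasing. The flow preserves its homotopy class.
\end{proof}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}[(a)]
\item The assumption $d\ge1$ in Theorem \ref{E} is necessary. The iterates of a map $\Sp^2\to\Sp^2$ of degree two have exponentially growing Lipschitz constants.
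\item Stable maps between finite complexes are realized after a fixed number of suspensions. Hence Theorem \ref{E} applies to every periodic family obtained from a self-map of Hopkins and Smith \cite{hs}, at any prime and any positive height.
\item Index theory gives the lower bound $\Dil_2(f)\ge m(m-1)/(n(n-1))$ for maps whose fibers have non-zero $\alpha$-invariant; see \cite[Section 3.4.2]{gromov19}. We do not know whether $\mathfrak c_m(\Sp^2)$ itself grows faster than linearly.
\end{enumerate}
\end{remark}

\section{Geometry of conical maps}\label{cones}

\noindent We replace maps between spheres by their homogeneous extensions. This turns suspension into a product with an identity map, and it allows us to subtract points. Lipschitz constants in this section and the next refer to euclidean distances.

\subsection{Cones and condition numbers}

A \emph{cone} is a closed subset $\Cc\ne\{0\}$ of a euclidean space that is invariant under multiplication by non-negative scalars. Its \emph{link} is $\{x\in\Cc:|x|=1\}$. A map $F:\Cc\to\Cc'$ is \emph{conical} if it is Lipschitz, positively homogeneous of degree one, and vanishes only at the origin. It induces the map $\hat F:=F/|F|$ between the links. Two conical maps are \emph{homotopic} if the induced maps are homotopic. Equivalently, they are joined by a continuous family of homogeneous maps that vanish only at the origin.

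The \emph{condition number} of $F$ is
$$\kappa(F):=\frac{\Lip(F)}{\min_{|x|=1}|F(x)|}\ge1,$$
and $\kappa[F]$ denotes the infimum of $\kappa$ over all conical maps homotopic to $F$. Multiplying $F$ by a positive constant changes neither number.

We write $\id_n$ for the identity of $\R^n$. The link of $\R^n\times\Cc$ is the $n$-fold unreduced suspension of the link of $\Cc$, and $\id_n\times F$ induces the $n$-fold suspension of $\hat F$, up to homotopy.

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}[\normalfont(a)]
\item $\kappa[F\circ G]\le\kappa[F]\,\kappa[G]$ and $\kappa[\id_n\times F]\le\kappa[F]$.
\item An $L$-Lipschitz map between links, with $L\ge1$, extends to a conical map $F$ with $\kappa(F)\le L$.
\item If $F:\R^{a+1}\to\R^{b+1}$ is conical, $a\ge1$, and $L>\kappa[F]$, then $\hat F$ is homotopic to a smooth map $f:\Sp^a\to\Sp^b$ with $\Lip(f)<L$.
\end{enumerate}
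\end{lemma}
\begin{proof}
(a) Lipschitz constants are submultiplicative, and the minima in the definition of $\kappa$ are supermultiplicative. For the second inequality, scale $F$ so that its minimum equals one. Then $\id_n\times F$ has the same minimum and the same Lipschitz constant as $F$.

(b) For unit vectors $x,x'$ and $r,r'\ge0$ we have
\begin{equation}\label{polar}
|rx-r'x'|^2=(r-r')^2+rr'|x-x'|^2.
\end{equation}
Hence the homogeneous extension is $L$-Lipschitz, and it preserves norms.

(c) We may assume $\kappa(F)<L$. Average $F$ over rotations close to the identity, using a smooth kernel. The result is smooth on $\Sp^a$ and uniformly close to $F$ there, and its Lipschitz constant is at most $\Lip(F)$. It remains to compose with the radial projection onto $\Sp^b$, which is $\mu^{-1}$-Lipschitz on $\{|y|\ge\mu\}$.
\end{proof}

\subsection{Two classes of retracts}

A cone $\Cc\subset\R^c$ is an \emph{$\ell$-retract}, where $\ell\ge1$, if there is a homogeneous $\ell$-Lipschitz map $\pi:\R^c\to\Cc$ that is the identity on $\Cc$. The map $\pi$ may vanish at points outside $\Cc$.

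Any continuous map $\varphi$ from a link into the link of such a cone is homotopic to one induced by a conical map. To see this, choose a Lipschitz map $\varphi'$ into $\R^c$ with $|\varphi'-\varphi|<1/\ell$. Then $\pi((1-s)\varphi+s\varphi')$ has no zeros for $s\in[0,1]$, and Lemma \ref{basic}(b) applies to $\pi\varphi'/|\pi\varphi'|$.

\begin{lemma}\label{complex}
Every finite simplicial complex $K$ with $c$ vertices is homeomorphic to the link of a $(1+\sqrt c\,)$-retract in $\R^c$.
\end{lemma}
\begin{proof}
Label the vertices by $1,\dots,c$. Let $\Cc$ consist of the vectors with non-negative entries whose support is empty or a simplex of $K$. Its link is homeomorphic to $K$. Let $\tau(z)$ be the maximum of $0$ and the numbers $\min_{i\in\sigma}z_i$, where $\sigma$ runs over the non-empty sets of vertices that are not simplices. Define
$$\pi(z)_i:=\max\{z_i-\tau(z),0\}.$$
If the support $\sigma$ of $\pi(z)$ were non-empty and not a simplex, then $\min_{i\in\sigma}z_i>\tau(z)$, which is impossible. So $\pi$ takes values in $\Cc$. The function $\tau$ is homogeneous, is $1$-Lipschitz and vanishes on $\Cc$. The lemma follows.
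\end{proof}

For an odd integer $k\ge1$ consider the Veronese embedding
$$\Gamma_k:\Sp^a\to(\R^{a+1})^{\otimes k},\qquad\Gamma_k(x):=x^{\otimes k},$$
and let $\Vv_k$ be its image. If $x$ and $x'$ make the angle $\theta$, then
\begin{equation}\label{chord}
|\Gamma_k(x)-\Gamma_k(x')|^2=2(1-\cos^k\theta).
\end{equation}

\begin{lemma}\label{veronese}
For all $a\ge1$ and all odd $k$, the cone over $\Vv_k$ is a $7$-retract.
\end{lemma}
\begin{proof}
Let $p=\Gamma_k(x)$, $q=\Gamma_k(x')$ and $u=\cos^k\theta$. We claim that
\begin{equation}\label{reach}
\dist(q-p,T_p\Vv_k)\le|q-p|^2 .
\end{equation}
If $u\le0$, this holds because $|q-p|\ge1$. Suppose $0<u<1$. Differentiating $\Gamma_k$ at $x$ along the great circle through $x'$ gives a tangent vector $T$ with
$$|T|^2=k\quad\text{and}\quad\langle T,q-p\rangle=ku\tan\theta.$$
Since $k\tan^2\theta\ge k\log(1+\tan^2\theta)=-2\log u\ge2(1-u)$, we obtain
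\begin{align*}
\dist(q-p,T_p\Vv_k)^2&\le2(1-u)-ku^2\tan^2\theta\\
&\le2(1-u)(1-u^2)\le4(1-u)^2=|q-p|^4 .
\end{align*}
This proves \eqref{reach}.

By Federer's criterion \cite[Theorem 4.18]{federer}, inequality \eqref{reach} says that $\Vv_k$ has reach at least $1/2$. Consequently, the nearest point projection $\rho$ onto $\Vv_k$ is defined and $2$-Lipschitz on the closed $1/4$-neighbourhood of $\Vv_k$; see \cite[Theorem 4.8(8)]{federer}. For unit vectors $y$ put
$$\pi(y):=\max\{1-4\dist(y,\Vv_k),0\}\,\rho(y),$$
with the value $0$ outside that neighbourhood. This map is $6$-Lipschitz, has norm at most one, and fixes $\Vv_k$. By \eqref{polar}, its homogeneous extension is $7$-Lipschitz.
\end{proof}

\section{Estimates for compositions}\label{estimates}

\noindent For conical maps $V:\R^d\times\Cc'\to\Cc''$ and $W:\R^{d'}\times\Cc\to\Cc'$ define
$$V*W:=V\circ(\id_d\times W):\R^d\times\R^{d'}\times\Cc\to\Cc''.$$
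This operation is associative and respects homotopies. We allow $d$ and $d'$ to be zero.

\subsection{The composition lemma}

The point of the next estimate is that it does not depend on the number of factors.

\begin{lemma}\label{main lemma}
Let $V_i:\R^{d_i}\times\Cc_{i-1}\to\Cc_i$, $1\le i\le j$, be conical maps with $\kappa[V_i]\le\kappa$. Suppose that $\Cc_i\subset\R^{c_i}$ is an $\ell$-retract for $1\le i\le j-1$, and let $n\ge c_1+\dots+c_{j-1}$. Then
$$\kappa\big[\id_n\times(V_j*\cdots*V_1)\big]\le(2\ell+2)(1+2\ell\kappa).$$
\end{lemma}
\begin{proof}
By Lemma \ref{basic}(a) we may assume $n=c_1+\dots+c_{j-1}$. After increasing $\kappa$ by an arbitrarily small amount, choosing representatives and rescaling them, we may also assume that
\begin{equation}\label{normal}
|V_i(x)|\ge2|x|\quad\text{and}\quad\Lip(V_i)\le2\kappa .
\end{equation}
Let $\pi_i$ be the retraction onto $\Cc_i$ for $1\le i\le j-1$, and let $\pi_0$ be the identity of $\Cc_0$. Write a point of the domain as
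$$\xi=(z_1,\dots,z_{j-1};\,t_j,\dots,t_1;\,z_0),\qquad z_i\in\R^{c_i}\ (i\ge1),\quad t_i\in\R^{d_i},\quad z_0\in\Cc_0 .$$
Set $w_0:=z_0$ and
\begin{align*}
w_i&:=V_i(t_i,\pi_{i-1}z_{i-1})\in\Cc_i,&&1\le i\le j,\\
e_i&:=z_i-w_i,&&0\le i\le j-1.
\end{align*}
Note that $e_0=0$. With $e=(e_1,\dots,e_{j-1})$, define
$$F(\xi):=(e,w_j)\in\R^n\times\Cc_j .$$
This map is homogeneous. We estimate it from both sides and then identify its homotopy class.

\smallskip\noindent
\emph{Step 1: The Lipschitz constant.} Each $w_i$, $i\ge1$, depends only on $(t_i,z_{i-1})$, and these groups of variables are disjoint. Hence $\xi\mapsto(w_1,\dots,w_j)$ is $2\ell\kappa$-Lipschitz, and
\begin{equation}\label{upper}
\Lip(F)\le1+2\ell\kappa .
\end{equation}

\smallskip\noindent
\emph{Step 2: The lower bound.} Since $\pi_{i-1}$ fixes $w_{i-1}$, we have
$$|\pi_{i-1}z_{i-1}-w_{i-1}|\le\ell|e_{i-1}|.$$
Together with \eqref{normal}, this gives
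\begin{equation}\label{backward}
|(t_i,w_{i-1})|\le\tfrac12|w_i|+\ell|e_{i-1}|,\qquad1\le i\le j.
\end{equation}
Let $X^2:=\sum_{i=1}^j|(t_i,w_{i-1})|^2$. Then $\sum_{i=1}^j|w_i|^2\le X^2+|w_j|^2$, so \eqref{backward} and Minkowski's inequality yield
$$X\le\tfrac12\big(X+|w_j|\big)+\ell|e|.$$
Thus $X\le|w_j|+2\ell|e|$. Because $z_i=w_i+e_i$, it follows that
\begin{equation}\label{lower}
|\xi|\le X+|e|\le(2\ell+2)\,|F(\xi)|.
\end{equation}
By \eqref{upper} and \eqref{lower}, the map $F$ is conical and $\kappa(F)\le(2\ell+2)(1+2\ell\kappa)$.

\smallskip\noindent
\emph{Step 3: The homotopy class.} For $s\in[0,1]$, let $\Psi_s$ replace $z_i$ by $z_i-sw_i$ for $1\le i\le j-1$, leaving $t=(t_j,\dots,t_1)$ and $z_0$ unchanged. If $\Psi_s(\xi)=0$, then $t=0$ and $z_0=0$, and we find successively that $z_1=0,\dots,z_{j-1}=0$. So $\Psi_1$ is homotopic to the identity $\Psi_0$.

Next, define $G_s(e;t;z_0):=(e,u_j)$, where
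$$u_0:=z_0,\qquad u_i:=V_i\big(t_i,\pi_{i-1}(u_{i-1}+se_{i-1})\big),\qquad e_0:=0 .$$
If $e\ne0$, the first component of $G_s$ is non-zero. If $e=0$, the second component equals $(V_j*\cdots*V_1)(t,z_0)$, which vanishes only when $(t,z_0)=0$. Therefore $G_1$ is homotopic to
$$G_0=\id_n\times(V_j*\cdots*V_1).$$
Finally, when $G_1$ is evaluated at $\Psi_1(\xi)$, induction on $i$ gives $u_i=w_i$. Hence $F=G_1\circ\Psi_1$, and $F$ is homotopic to $G_0$.
\end{proof}

\subsection{Estimates for iterates}

Lemma \ref{main lemma} needs spare coordinates. In an iterate of a map that lowers the dimension, the first half of the factors can borrow them from the second half.

\begin{proposition}\label{iterates}
Let $\Cc\subset\R^c$ be an $\ell$-retract, and let $V:\R^d\times\Cc\to\Cc$ be conical, with $d\ge1$. Let $V^k$ be the $k$-fold product $V*\cdots*V$, where $V^0$ is the identity. Then there are constants $C,\gamma>0$ such that, for all $k,n\ge0$,
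$$\kappa[\id_n\times V^k]\le C\Big(1+\frac k{n+1}\Big)^\gamma .$$
\end{proposition}
\begin{proof}
Put
$$\Lambda(n,k):=\kappa[\id_n\times V^k],\qquad\Lambda^*(r):=\max_{0\le s\le r}\Lambda(0,s),\qquad B:=12\ell^2 .$$
If $k\le jr$, then $V^k$ is a product of $j$ factors $V^{s}$ with $0\le s\le r$. Since $(2\ell+2)(1+2\ell\kappa)\le B\kappa$, Lemma \ref{main lemma} gives
\begin{equation}\label{room}
\Lambda(n,k)\le B\Lambda^*(r)\quad\text{whenever}\quad k\le jr\ \text{ and }\ c(j-1)\le n .
\end{equation}
The choice $r=c$ and $j=\lceil k/c\rceil$ shows that
\begin{equation}\label{bounded}
\Lambda(n,k)\le A:=B\Lambda^*(c)\quad\text{for all }n\ge k\ge1.
\end{equation}

Now let $k\ge2$, $k'=\lceil k/2\rceil$ and $k''=\lfloor k/2\rfloor$. We have
$$V^k=V^{k'}\circ(\id_{dk'}\times V^{k''})\quad\text{and}\quad dk'\ge k''.$$
From Lemma \ref{basic}(a) and \eqref{bounded} we get $\Lambda(0,k)\le A\,\Lambda(0,k')$. As $\Lambda(0,1)\le A$, induction gives
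\begin{equation}\label{poly}
\Lambda^*(k)\le A^{1+\lceil\log_2k\rceil}\le A^2k^\gamma,\qquad\gamma:=\log_2A,\quad k\ge1 .
\end{equation}

For general $n\ge0$ and $k\ge1$, take $j=\lfloor n/c\rfloor+1$ and $r=\lceil k/j\rceil$. Then $j\ge(n+1)/c$, and so $r\le1+ck/(n+1)$. Inequalities \eqref{room} and \eqref{poly} prove the proposition with $C=BA^2c^\gamma$. The case $k=0$ is trivial.
\end{proof}

\section{The flow, a slicing lemma and periodic families}\label{topology}

\subsection{The two thresholds}

We use the following form of \cite[Theorem 1.3]{ttw}. The assertion about the rate is contained in its proof in \cite[Section 4.1]{ttw}.

\begin{theorem}[Tsai, Tsui and Wang]\label{flow}
Let $N$ be a closed Riemannian manifold of dimension $n$, let $m\ge n\ge2$, and suppose that $\sigma_N<(2m-n-1)/(n-1)$. Then the graphical mean curvature flow $f_t$ of a strictly area decreasing map $f_0:\Sp^m\to N$ exists for all time and remains strictly area decreasing. Moreover, $\Lip(f_t)\to0$ at a rate that depends on $f_0$ only through upper bounds for $\Lip(f_0)$ and $(1-\Dil_2(f_0))^{-1}$.
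\end{theorem}

Recall that $\mathcal A_{m,c}(N)$ is contractible onto the constants if and only if, for all $j\ge0$, every map of pairs
$$(B^j,\partial B^j)\to(\mathcal A_{m,c}(N),N)$$
is homotopic relative to $\partial B^j$ to a map into $N$. Here $B^j$ is the closed unit ball.

\begin{lemma}\label{lowerbound}
If $m\ge n=\dim N\ge2$ and $\max\sigma_N>0$, then
$$\mathfrak c_m(N)\ge\frac{2m-n-1}{(n-1)\max\sigma_N}.$$
\end{lemma}
\begin{proof}
Let $c>0$ be smaller than the right hand side, and multiply the metric of $N$ by $1/c$. Then Theorem \ref{flow} applies, and $\mathcal A_{m,c}(N)$ becomes the set of strictly area decreasing maps. The flow fixes the constant maps and depends continuously on the initial map on finite time intervals. In finite time, it therefore deforms any compact family into a family of maps with arbitrarily small Lipschitz constant.

Fix $x_0\in\Sp^m$, and contract each such map $f$ along geodesics to the point $f(x_0)$. This deformation is continuous in $f$, fixes the constants, and keeps the Lipschitz constants small.
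\end{proof}

\begin{lemma}[Slicing lemma]\label{slicing}
For all $j\ge0$ we have $\mathfrak c_m(N)\le\mathfrak e_{m+j}(N)$.
\end{lemma}
\begin{proof}
Let $f:\Sp^{m+j}\to N$ be smooth and essential, and let $c>\Dil_2(f)$. The map
$$h:B^j\times\Sp^m\to\Sp^{m+j},\qquad h(u,x):=\big(\sqrt{1-|u|^2}\,x,u\big),$$
is the quotient map that collapses each sphere $\{u\}\times\Sp^m$ with $u\in\partial B^j$. The slices $f_u:=f\circ h(u,\cdot)$ lie in $\mathcal A_{m,c}(N)$ and are constant for $u\in\partial B^j$. A deformation of this family into the constants, relative to $\partial B^j$, would descend to a homotopy from $f$ to a map that factors through $B^j$. Since $f$ is essential, no such deformation exists.
\end{proof}

\subsection{Periodic families}

We collect the essential maps to which Theorem \ref{E} will be applied. Both lemmas restate known results in the form that we need. Let $M^j(r)$ denote the Moore space obtained by attaching a $j$-cell to $\Sp^{j-1}$ by a map of degree $r$. Let $\iota$ be the inclusion of $\Sp^{j-1}$, and let $\delta$ be the collapse onto $\Sp^j$.

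\begin{lemma}\label{alpha}
Let $p$ be an odd prime, $q=2p-2$ and $Z=M^{2p+1}(p)$. There are maps $v:\Sigma^qZ\to Z$ and $g:Z\to\Sp^3$ such that, for all $k\ge0$, the stable class of
$$\phi_k=g\circ v^k\circ\Sigma^{kq}\iota:\Sp^{2p+kq}\to\Sp^3$$
has order $p$.
\end{lemma}
\begin{proof}
Adams \cite[Theorem 1.7 and Section 12]{adams} constructed a stable self-map $v$ of degree $q$ of the mod $p$ Moore space such that the stable classes $\alpha_k=\delta\circ v^k\circ\iota$ have order $p$ for all $k\ge1$. The space $Z$ is $(2p-1)$-connected, and $\dim\Sigma^qZ=4p-1$. By Freudenthal's theorem, $v$ is realized by a map $\Sigma^qZ\to Z$.

By Serre's computation of the first $p$-torsion \cite{serre}, the class $\alpha_1$ is the stabilization of an element of order $p$ in $\pi_{2p}(\Sp^3)$. Extend this element to a map $g:Z\to\Sp^3$. Stably, $g$ and $\delta\circ v$ agree on the bottom cell. The stable $q$-stem is finite and has no $p$-torsion, so the two maps agree stably. Hence $\phi_k$ stabilizes to $\pm\alpha_{k+1}$.
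\end{proof}

To reach all dimensions for the target $\Sp^2$, we use the $p$-primary $v_1$-periodic homotopy groups; see \cite{davis}. The group $v_1^{-1}\pi_{i}(X;\Z/p^e)$ is the direct limit of the groups $[M^j(p^e),X]$ under composition with Adams maps, where $j\equiv i$ modulo the period of these maps. For $e=1$ and $p\in\{2,3\}$ the period divides $8$. One then defines
$$v_1^{-1}\pi_i(X;p):=\varinjlim_e\,v_1^{-1}\pi_{i+1}(X;\Z/p^e).$$
This limit is taken along the maps $M^j(p^{e+1})\to M^j(p^e)$ of degree one on the bottom cell and degree $p$ on the top cell. By the Bockstein sequence, every element of order $p$ comes from the term $e=1$.

The groups of odd spheres were computed by Mahowald \cite{mahowald} for $p=2$ and by Thompson \cite{thompson} for odd $p$; see also \cite[Section 4]{davis}. We need only that $v_1^{-1}\pi_i(\Sp^3;p)$ is a non-zero finite $p$-group in the cases
\begin{equation}\label{residues}
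p=2,\ \ i\not\equiv1,2\pmod 8,\qquad\text{and}\qquad p=3,\ \ i\equiv1,2\pmod 4 .
\end{equation}
Every residue class modulo $8$ occurs in \eqref{residues}.

\begin{lemma}\label{allresidues}
For every integer $i$ there are $p\in\{2,3\}$, an integer $a\equiv i\pmod8$ with $a\ge3$, and maps $v:\Sigma^8Z\to Z$ and $g:Z\to\Sp^3$, where $Z=M^{a+1}(p)$, such that
$$\phi_k=g\circ v^k\circ\Sigma^{8k}\iota:\Sp^{a+8k}\to\Sp^3$$
is essential for all $k\ge0$.
\end{lemma}
\begin{proof}
Choose $p$ as in \eqref{residues} and an element $x\in v_1^{-1}\pi_i(\Sp^3;p)$ of order $p$. It is represented by a map $g:M^{a+1}(p)\to\Sp^3$ with $a\equiv i\pmod8$ and $a$ as large as we wish. Let $v$ be the Adams map if $p=2$, and its second iterate if $p=3$. Then $g\circ v^k$ represents $x$ for every $k$.

Suppose that $\phi_k$ is null-homotopic. Then $g\circ v^k\simeq y\circ\delta$ for some $y$ in the finite group $\pi_{j}(\Sp^3)$, where $j=a+1+8k$. The image of this class in $[M^{j}(p^e),\Sp^3]$ is $(p^{e-1}y)\circ\delta$. For large $e$, the element $p^{e-1}y$ has order prime to $p$ and is therefore divisible by $p^e$. On $M^j(p^e)$, the collapse $\delta$ followed by a map of degree $p^e$ is null-homotopic. Thus $x=0$, a contradiction.
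\end{proof}

\section{Proofs of the main results}\label{proofs}

\noindent We start with Theorems \ref{E} and \ref{D}, which use only Sections \ref{cones} and \ref{estimates}.

\medskip\noindent
\textbf{Proof of Theorem \ref{E}.}
Up to homotopy equivalence, $Z$ is a finite simplicial complex. By Lemma \ref{complex} we may assume that it is the link of an $\ell$-retract $\Cc\subset\R^c$. The natural map from the unreduced to the reduced suspension is a homotopy equivalence. Hence $\iota$, $v$ and $g$ are represented by conical maps
$$I:\R^{a+1}\to\Cc,\qquad V:\R^d\times\Cc\to\Cc,\qquad G:\Cc\to\R^{b+1},$$
and $\Sigma^n\phi_k$ is represented by
$$(\id_n\times G)\circ(\id_n\times V^k)\circ(\id_{n+kd}\times I).$$
By Lemma \ref{basic}(a) and Proposition \ref{iterates}, the number $\kappa[\,\cdot\,]$ of this map is at most
$$\kappa(G)\,\kappa(I)\,C\Big(1+\frac k{n+1}\Big)^\gamma.$$
Lemma \ref{basic}(c) provides the required smooth map. \hfill$\square$

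\medskip\noindent
\textbf{Proof of Theorem \ref{D}.}
We may assume that $g$ is smooth, with $\Lip(g)\le L$. Choose $k=3^J\ge L^2$ with $J\ge1$, and factor $g$ as
$$\Sp^a=\Vv_1\longrightarrow\Vv_3\longrightarrow\Vv_9\longrightarrow\cdots\longrightarrow\Vv_k\longrightarrow\Sp^b .$$
The first $J$ arrows are the maps $\Gamma_{3r}\circ\Gamma_r^{-1}$, and the last one is $g\circ\Gamma_k^{-1}$. By \eqref{chord} and the inequality $1-u^3\le3(1-u)$ for $u\in[-1,1]$, the first $J$ arrows are $\sqrt3$-Lipschitz.

The last arrow is $2$-Lipschitz. Indeed, $\cos\theta\le e^{-\theta^2/2}$ on $[0,\pi/2]$, and $\cos^k\theta\le0$ on $[\pi/2,\pi]$. So \eqref{chord} gives
$$|\Gamma_k(x)-\Gamma_k(x')|^2\ge\min\{1,k\theta^2/2\},$$
whereas
$$|g(x)-g(x')|^2\le\min\{4,L^2\theta^2\}\le4\min\{1,k\theta^2/2\}.$$

By Lemma \ref{basic}(b), all arrows extend to conical maps with condition number at most $2$. By Lemma \ref{veronese}, the intermediate cones are $7$-retracts. We apply Lemma \ref{main lemma} with $d_i=0$, $\ell=7$ and $\kappa=2$. For all large $n$, it shows that $\Sigma^ng$ is induced by a conical map $F$ with
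$$\kappa[F]\le16\cdot29=464 .$$
The first claim now follows from Lemma \ref{basic}(c). The second follows because $\pi_{n+s}(\Sp^n)$ is finite and independent of $n$ for $n\ge s+2$. \hfill$\square$

\medskip\noindent
\textbf{Proof of Theorem \ref{A}.}
Apply Theorem \ref{E}, with $n=0$, to the eight families given by Lemma \ref{allresidues}. We obtain constants $m_0$ and $C_1$ such that, for every $m\ge m_0$, there is a smooth essential map $\Sp^m\to\Sp^3$ with Lipschitz constant at most $m^{C_1}$. The Hopf fibration is $2$-Lipschitz and induces an isomorphism $\pi_m(\Sp^3)\to\pi_m(\Sp^2)$ for $m\ge3$. Composing with it gives essential maps into $\Sp^2$ with Lipschitz constant at most $2m^{C_1}$.

The group $\pi_m(\Sp^2)$ is non-zero for every $m\ge2$; see \cite{imw}. So the finitely many dimensions $2\le m<m_0$ are covered by enlarging the exponent. This proves the first statement and the upper bound for $\mathfrak e_m(\Sp^2)$. The remaining inequalities are Lemmas \ref{lowerbound} and \ref{slicing}. \hfill$\square$

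\medskip\noindent
\textbf{Proof of Theorem \ref{B}.}
(b) Write $m-n=4k+3$, and take the map $\phi_k:\Sp^{4k+6}\to\Sp^3$ of Lemma \ref{alpha} for $p=3$. Then $\Sigma^{n-3}\phi_k:\Sp^m\to\Sp^n$ is stably essential. Since $n-2\ge n/3$, we have
$$1+\frac k{n-2}\le1+\frac{m-n}n=\frac mn,$$
and Theorem \ref{E} gives the asserted bound.

(a) For $m\ge n$ we have $(2m-n-1)/(n-1)\ge m/n$, so the lower bound follows from Lemma \ref{lowerbound}. For $n=2$ the upper bound is contained in Theorem \ref{A}. For $n\ge3$, choose $m'$ with $m\le m'\le m+3$ and $m'-n\equiv3\pmod4$. Then $m'\le2m$, and Lemma \ref{slicing} together with (b) yields
$$\mathfrak c_m(\Sp^n)\le\mathfrak e_{m'}(\Sp^n)\le C^2(2m/n)^{2C}.$$
It remains to enlarge $C$. \hfill$\square$

\medskip\noindent
\textbf{Proof of Theorem \ref{C}.}
(b) Let $\widetilde N$ be the universal cover of $N$, which is closed. Let $E\to\widetilde N$ be a principal torus bundle whose Chern classes form a basis of the free abelian group $H^2(\widetilde N;\Z)$. If this group vanishes, set $E=\widetilde N$. The homotopy sequence shows that $E$ is simply connected, that $\pi_2(E)$ is finite, and that $\pi_m(E)\to\pi_m(N)$ is an isomorphism for $m\ge3$.

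Since $E$ is closed and orientable, there is a smallest $a\ge1$ with $H_a(E;\mathbb Q)\ne0$, and $a\ge3$. By the rational Hurewicz theorem, there is a smooth map $x:\Sp^a\to E$ that is non-zero in rational homology. Stable cohomotopy agrees rationally with cohomology \cite{serre}. Hence there is a stable map $r:E\to\Sp^a$ such that $r\circ x$ has degree $D\ne0$.

Choose an odd prime $p$ that does not divide $D$, and let $\phi_k$ be as in Lemma \ref{alpha}. The stable class of $r\circ x\circ\Sigma^{a-3}\phi_k$ is $D$ times a class of order $p$, so it is non-zero. Thus $x\circ\Sigma^{a-3}\phi_k$ is essential in $E$, and its projection to $N$ is essential as well. These maps are defined on spheres of dimension
$$m=a+2p-3+k(2p-2),\qquad k\ge0.$$
The map $x$ and the projection $E\to N$ are fixed and smooth. Therefore Theorem \ref{E} gives representatives with Lipschitz constant at most $m^C$, for a suitable $C$.

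(a) The Cartan--Hadamard theorem implies $\max\sigma_N>0$, so the lower bound is Lemma \ref{lowerbound}. Every $m\ge2$ is followed, within a bounded distance, by a member of the progression in (b). The upper bound now follows from Lemma \ref{slicing}, after enlarging $C$. \hfill$\square$

\end{document}
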